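\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\sw}{\mathsf{w}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Arbitrarily small waves break in the Whitham equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
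\keywords{wave breaking; Whitham equation; small data; modulational instability}
\subjclass[2020]{35B44, 35Q35, 35S10, 76B15}

\begin{document}

\begin{abstract}
We prove that the Whitham equation has breaking solutions whose initial data are smooth, compactly supported, and arbitrarily small in the supremum norm, together with any given number of derivatives. Thus wave breaking requires neither a steep nor a high initial wave. Moreover, it occurs for an open and dense set of data in each of these norms.
\end{abstract}

\maketitle

\section{Introduction}

In the shallow water equations a compressive wave breaks however small it is, while in the Korteweg--de Vries equation no wave breaks. Whitham \cite{W67,W74} sought a model between the two. After normalization, it reads
\begin{equation}\label{E:W}
\p_tu+u\p_xu+L\p_xu=0,\qquad \widehat{Lf}(\xi)=c(\xi)\hat f(\xi),\qquad c(\xi)=\sqrt{\frac{\tanh\xi}{\xi}}.
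\end{equation}
A datum $u_0\in H^\infty(\R)$ generates a unique smooth solution on a maximal interval $[0,T_*)$; see \cite{Kato}. We say that the solution \emph{breaks} if
\[
T_*<\infty,\qquad \sup_{t<T_*}\|u(\cdot,t)\|_{L^\infty}<\infty,\qquad
\liminf_{t\to T_*-}\ \inf_{x\in\R}\p_xu(x,t)=-\infty.
\]

Following work of Seliger \cite{Sel}, Naumkin and Shishmar\"ev \cite{NS}, and Constantin and Escher \cite{CE} on related kernels, Hur \cite{Hur} proved wave breaking in \eqref{E:W}, as Whitham had conjectured. Her data belong to a Gevrey class and satisfy $(\inf u_0')^2\gg1+\|u_0\|_{H^3}$. Saut and Wang \cite{SW} removed the Gevrey hypothesis. Oh and Pasqualotto \cite{OP} described the singularity for an open set of steep data. Recently Botelho, Nguyen and Roy \cite{BNR} obtained the criterion
\[
-\inf u_0'>C\|u_0'\|_{L^\infty}^{1/3}\|u_0'''\|_{L^2}^{1/6}.
\]
In all these results the nonlinearity dominates the dispersion from the start. The last criterion, for instance, forces $\|u_0\|_{L^\infty}\|u_0'\|_{L^\infty}$ to exceed an absolute constant, by interpolation. For small data, on the other hand, dispersion prolongs the lifespan \cite{EWang}. It is natural to ask whether there is a size below which no wave breaks. We show that there is none.

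\begin{theorem}[Breaking of small waves]\label{thm:small}
For any integer $m\geq1$ and any $\eta\in(0,1)$ there exists $f\in C_c^\infty(\R)$ with
\[
\|f\|_{W^{m,\infty}(\R)}<\eta
\]
such that the solution of \eqref{E:W} with $u(\cdot,0)=f$ breaks.

Moreover, given $\Lambda\geq1$, one can choose $f$, a bounded interval $I$ and $\delta>0$ so that the solution breaks for every $u_0\in H^\infty(\R)$ with $\|u_0'\|_{L^\infty(\R)}\leq\Lambda$ and $\|u_0-f\|_{L^\infty(I)}\leq\delta$.
\end{theorem}

\begin{theorem}[Breaking is generic]\label{thm:generic}
Let $m\geq1$, and give $H^\infty(\R)$ the norm of $W^{m,\infty}(\R)$. The set of data whose solutions break contains an open and dense set.
\end{theorem}

The datum in Theorem~\ref{thm:small} is a very long train of small periodic waves, slowly modulated. We do not control its $L^2$ norm, and the proof does not decide whether data that are small in $H^s(\R)$ can break. Unlike \cite{Hur}, we obtain no explicit bound on $T_*$, and the slope is shown to diverge only in the sense of the lower limit.

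The proof has three parts. First, a solution that never breaks cannot drop by more than a fixed amount between two adjacent intervals of equal length. This is an estimate of Ole\u{\i}nik type. Related ones appear in \cite{BN} and in \cite{MX}, where they are also used to bound lifespans.

Second, we produce an arbitrarily large drop from arbitrarily small data in Whitham's modulation equations \cite{W74}. Short periodic waves of \eqref{E:W} are subject to the Benjamin--Feir instability, as Hur and Johnson \cite{HJ} proved. The modulation equations therefore have two complex characteristics, besides a real one that carries long waves. We find that the plane field spanned by the complex eigenvectors is not integrable. Hence, when the wave number and the amplitude run through a small loop, a long wave is slightly amplified. We let a weak long wave focus, and repeat the loop on smaller and smaller scales until that wave is strong. In hyperbolic $3\times3$ systems, amplification by repeated interactions was found in \cite{JMR,Jen}.

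Third, we show that an exact solution of \eqref{E:W} follows the modulated wave. Modulation equations have been justified for other models through the initial value problem, with analytic data or in stable regimes \cite{DuS,BKZ}. Here errors grow exponentially, so we prescribe no initial datum. Instead we solve the linearized equation in space-time, as one does for operators of real principal type \cite{Hor}.

Section~\ref{sec:main} deduces the theorems from two propositions. They are proved in Sections~\ref{sec:drop}--\ref{sec:linear}. Three elementary lemmas are proved in the appendix.

\section{Proof of Theorems \ref{thm:small} and \ref{thm:generic}}\label{sec:main}

Throughout, $D=-i\p$ and $\omega(\xi)=\xi c(\xi)$. The function $\omega$ is odd and analytic in a strip. It satisfies $\omega''<0$ on $(0,\infty)$, where it is the geometric mean of $\xi$ and $\tanh\xi$. The difference $\omega(\xi)-\sqrt\xi$ decays exponentially with all derivatives as $\xi\to\infty$. By \cite[Section~2]{EW}, $Lf=K*f$, where $K$ is even, $\int K=1$, and
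\begin{equation}\label{I:K}
|K^{(j)}(y)|\leq C_j|y|^{-1/2-j}e^{-|y|}\qquad\text{for $j=0,1,2,\dots$}.
\end{equation}

\begin{lemma}\label{lem:drop}
Let $u$ solve \eqref{E:W} with $\|u_0'\|_{L^\infty}\leq\Lambda$. If $T_*<\infty$ then $u$ breaks. If $T_*=\infty$ then, for all $x,y\in\R$, $t\geq0$ and $l>0$,
\begin{gather}
|u(x,t)-u(y,t)|\leq C_0(1+|x-y|),\label{I:osc}\\
\frac1l\int_{x-l}^xu(y,t)\,dy-\frac1l\int_x^{x+l}u(y,t)\,dy\leq C_0,\label{I:drop}
\end{gather}
where $C_0$ depends only on $\Lambda$.
\end{lemma}

We call $\p_t\tilde u+\tilde u\p_x\tilde u+L\p_x\tilde u$ the \emph{residual} of $\tilde u$. The next lemma is a substitute for finite speed of propagation.

\begin{lemma}\label{lem:cone}
Given $\Lambda$ and $B$, the following holds for all sufficiently large $V$. Let $t_0<t_1\leq-1$, and let $u$ solve \eqref{E:W} for all $t\geq t_0$ with $|\p_xu(\cdot,t_0)|\leq\Lambda$. Let $\tilde u\in C([t_0,t_1];W^{2,\infty})$ have residual $r$. Assume that
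\[
|\p_x\tilde u|\leq1,\qquad\int_{t_0}^{t_1}\|r\|_{L^\infty}^2\,dt\leq\frac18,
\]
and that $|\tilde u|\leq B$ and $r=0$ for $|x|\leq V|t|$. Let
\[
E(t)=\int e^{V|t|-|x|}(u-\tilde u)^2\,dx.
\]
If $E(t_0)\leq1/2$ then $E(t_1)\leq1$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app}.

\subsection*{The modulation equations}
Let $k$ range over a compact subset of $(0,\infty)$ and let $|a|$ be small. Bifurcation from a simple eigenvalue (see \cite{EK,HJ}) gives a speed $\sigma(k,a)$ and a smooth, even, $2\pi$-periodic function $\phi(\theta;k,a)$, both analytic in $(k,a)$, such that
\begin{equation}\label{E:stokes}
\p_\theta\big(c(kD_\theta)\phi-\sigma\phi+\tfrac12\phi^2\big)=0.
\end{equation}
We normalize $\phi$ to have mean zero and first harmonic $a\cos\theta$. Then
\[
\phi=a\cos\theta+\frac{a^2\cos2\theta}{4(c(k)-c(2k))}+O(a^3),\qquad
\sigma=c(k)+\frac{a^2}{8(c(k)-c(2k))}+O(a^4).
\]
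For every constant $b$, the function $b+\phi(k(x-(b+\sigma)t))$ solves \eqref{E:W}.

Let $\langle\cdot\rangle$ denote the mean in $\theta$, and put
\[
A=\frac{\langle\phi^2\rangle}{2k},\qquad h=\big\langle\tfrac12\phi\,c(kD_\theta)\phi+\tfrac16\phi^3\big\rangle.
\]
These are even in $a$, so $h$ is an analytic function of $(k,A)$ near $A=0$. By \eqref{E:stokes},
\[
dh=\sigma\,d(kA)+\tfrac1{2k}\langle\phi\,(\omega'-c)(kD_\theta)\phi\rangle\,dk,\qquad
2\sigma kA=\langle\phi\,c(kD_\theta)\phi+\tfrac12\phi^3\rangle.
\]
It follows that
\begin{gather}
h_A=k\sigma,\qquad kh_k+Ah_A-h=\big\langle\tfrac13\phi^3+\tfrac12\phi\,\omega'(kD_\theta)\phi\big\rangle,\label{E:flux}\\
h=\omega(k)A+\tfrac12g(k)A^2+O(A^3),\qquad g(k)=\frac{k^2}{2(c(k)-c(2k))}.\notag
\end{gather}
In the slow variables $\bX=(X,T)=\e(x,t)$, the modulation equations are
\begin{equation}\label{E:mod}
\begin{gathered}
\p_Tb+\p_X(b+\tfrac12b^2+kA)=0,\\
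\p_Tk+\p_X(kb+h_A)=0,\qquad\p_TA+\p_X(Ab+h_k)=0.
\end{gathered}
\end{equation}
Their characteristic speeds are $b$ plus the eigenvalues of
\begin{equation}\label{E:matrix}
\begin{pmatrix}1&A&k\\k&h_{kA}&h_{AA}\\A&h_{kk}&h_{kA}\end{pmatrix}.
\end{equation}
With $\nu=1-\omega'(k)>0$, an expansion of the determinant shows that these speeds are
\begin{equation}\label{E:speeds}
\lambda=b+1+O(A),\qquad\lambda_\pm=b+\omega'(k)\pm\sqrt{\omega''(k)(g-k^2/\nu)A}+O(A).
\end{equation}
As $k\to\infty$ we have $\nu\to1$ and $g\sim g_0k^{5/2}$, where $g_0=1/(2-\sqrt2)$. We fix $k_0$ so large that $\nu\geq1/2$, $g>k^2/\nu$, and \eqref{I:curv} below hold for all $k\geq k_0/4$. We work with states satisfying
\begin{equation}\label{A:states}
|b|\leq B,\qquad k_0/4\leq k\leq k_1,\qquad 0<a<a_0.
\end{equation}
If $a_0$ is small in terms of $k_1$, then $\lambda$ is real and $\lambda_\pm$ are not. Let
\[
\cT=\{(X,T):-1\leq T\leq-\rho,\ |X|\leq V|T|\}.
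\]

\begin{proposition}\label{prop:mod}
Given $\Delta>0$ and $\eta'\in(0,1)$, there exist $B$ and $k_1$ with the following property. For every $a_0>0$ and every sufficiently large $V$, there exist $\rho\in(0,1)$ and a smooth solution of \eqref{E:mod} near $\cT$ which satisfies \eqref{A:states}, has $|b|<2\eta'$ at $T=-1$, and obeys
\begin{equation}\label{I:big}
\frac1{V\rho}\int_{-V\rho}^0b(X,-\rho)\,dX-\frac1{V\rho}\int_0^{V\rho}b(X,-\rho)\,dX>\Delta.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:exact}
Given $B$ and $k_1$, there exists $a_0>0$ with the following property. Consider a smooth solution of \eqref{E:mod} near $\cT$ which satisfies \eqref{A:states}, and let $m\geq2$. For all small $\e>0$ there exists $\tilde u\in C([-1/\e,-\rho/\e];W^{m,\infty}(\R))$ such that:
\begin{itemize}
\item[(i)] $|\p_x\tilde u|\leq1$, the residual $r$ vanishes for $\e(x,t)\in\cT$, and $\int\|r\|_{L^\infty}^2dt=O(\e)$;
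\item[(ii)] for $\bX=\e(x,t)$ in a fixed neighborhood of $\cT$,
\[
\tilde u=b(\bX)+\phi\big(\Theta(\bX;\e)/\e;k(\bX),a(\bX)\big)+O(\e),
\]
together with $m$ derivatives in $x$. Here $\Theta$ is smooth in $(\bX,\e)$ and $\p_X\Theta=k+O(\e)$.
\end{itemize}
\end{proposition}

\subsection*{Proof of Theorem \ref{thm:small}}
We may assume that $m\geq2$. Take $C_0$ from Lemma~\ref{lem:drop}, and take $B,k_1$ from Proposition~\ref{prop:mod} with $\Delta=C_0+1$ and $\eta'$ small. Choose $a_0$ as in Proposition~\ref{prop:exact}, and so small that $\|\phi(k\,\cdot\,;k,a)\|_{W^{m,\infty}}\leq\eta'$ under \eqref{A:states}. Choose $V$ large enough for Proposition~\ref{prop:mod}, and for Lemma~\ref{lem:cone} with the bound $B+2$. The two propositions then provide $\tilde u$.

Put $t_0=-1/\e$, $t_1=-\rho/\e$, and
\[
I=\{|x|\leq V/\e+\e^{-1/2}\},\qquad\delta=e^{-V/\e}.
\]
For small $\e$, the $W^{m,\infty}$ norm of $\tilde u(\cdot,t_0)$ on the unit neighborhood of $I$ is at most $C_m\eta'$. Cutting off and mollifying, we obtain $f\in C_c^\infty(\R)$ with $|f-\tilde u(\cdot,t_0)|\leq\delta$ on $I$ and $\|f\|_{W^{m,\infty}}\leq C_m'\eta'<\eta$.

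Let $u_0$ be as in the theorem, and prescribe it at time $t_0$. Suppose that the solution does not break. It is then global by Lemma~\ref{lem:drop}. Since
\[
|u_0-\tilde u(\cdot,t_0)|\leq2\delta+(\Lambda+1)\operatorname{dist}(\cdot,I),
\]
we have $E(t_0)\leq1/2$ for small $\e$. Lemma~\ref{lem:cone} gives $\int_{|x|\leq V\rho/\e}(u-\tilde u)^2dx\leq1$ at time $t_1$. Recall that $\phi$ has mean zero. Hence, as $\e\to0$, the means of $u(\cdot,t_1)$ over $[-V\rho/\e,0]$ and $[0,V\rho/\e]$ differ from those in \eqref{I:big} by $o(1)$, uniformly in $u_0$. This contradicts \eqref{I:drop} once $\e$ is fixed small enough. \qed

\subsection*{Proof of Theorem \ref{thm:generic}}
The space $C_c^\infty(\R)$ is dense in the given norm. Let $u_1\in C_c^\infty(\R)$, and apply Theorem~\ref{thm:small} with $\Lambda=\|u_1'\|_{L^\infty}+2$. Choose $x_0$ so that $x_0+I$ misses $\supp u_1$. Then $u_1+f(\cdot-x_0)$ lies within $\eta$ of $u_1$. By translation invariance, every datum within $\min(\delta,1)$ of it breaks. \qed

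\section{Proof of Proposition \ref{prop:mod}}\label{sec:drop}

\subsection*{A closed path which amplifies long waves}
Let $\mu=\lambda-b$ be the real eigenvalue of \eqref{E:matrix}. It is simple at $A=0$. Its left and right eigenvectors are
\[
\ell=db+\beta\,dk+\alpha\,dA,\qquad\mathbf r=\p_b+\alpha\p_k+\beta\p_A,
\]
where $\alpha,\beta$ are analytic in $(k,A)$ and
\[
\mu=1+k\beta+A\alpha,\qquad(\mu-h_{kA})\alpha=k+h_{AA}\beta,\qquad(\mu-h_{kA})\beta=A+h_{kk}\alpha.
\]
Write $\alpha=\alpha_0+\alpha_1A+\cdots$, $\beta=\beta_1A+\beta_2A^2+\cdots$ and $\mu=1+\mu_1A+\cdots$. Comparing coefficients, we find that
\begin{gather*}
\alpha_0=k/\nu,\qquad\beta_1=\alpha_0',\qquad\mu_1=(k\alpha_0)',\\
\nu\alpha_1=(\alpha_0g)'-\mu_1\alpha_0,\qquad
\nu\beta_2=\omega''\alpha_1+\tfrac12\alpha_0g''-(\mu_1-g')\alpha_0'.
\end{gather*}
Hence $\p_k\alpha-\p_A\beta=(\alpha_1'-2\beta_2)A+O(A^2)$, and
\[
\nu(\alpha_1'-2\beta_2)=\alpha_0''g-\omega''\alpha_1+\mu_1\alpha_0'-\mu_1'\alpha_0.
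\]
As $k\to\infty$ we have $\alpha_0=k+\frac12k^{1/2}+O(1)$, $\alpha_0''\sim-\frac18k^{-3/2}$, $\omega''\sim-\frac14k^{-3/2}$ and $\alpha_1\sim\frac72g_0k^{5/2}$. The last two terms above add up to $O(k^{1/2})$. Therefore $\alpha_1'-2\beta_2\sim\frac34g_0k$, and we may assume that
\begin{equation}\label{I:curv}
\alpha_1'-2\beta_2\geq1\qquad\text{for $k\geq k_0/4$}.
\end{equation}

We label each integral curve of $\mathbf r$ by the value $\bn=(n_1,n_2)$ of $(k,A)$ at $b=0$. Then $(b,\bn)$ are coordinates for $b$ in any compact subset of $[-\frac12,\infty)$ and $\bn$ close to $(k_0,0)$. When $n_2=0$, we have $A=0$, $\p_bk=\alpha_0(k)\in[k,2k]$, and
\[
\frac{\p k}{\p n_1}=\frac{\p A}{\p n_2}=\frac{\alpha_0(k)}{\alpha_0(n_1)}.
\]
Write $\hat\ell=\ell/\ell(\mathbf r)=db-\vartheta(b,\bn)\cdot d\bn$. Since $d\bn$ annihilates $\mathbf r$, the system \eqref{E:mod} becomes
\begin{gather}
\p_T\bn+\mathbf B(b,\bn)\p_X\bn=0,\label{E:ell}\\
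(\p_T+\lambda\p_X)b=\vartheta(b,\bn)\cdot(\p_T+\lambda\p_X)\bn,\label{E:hyp}
\end{gather}
where the $2\times2$ matrix $\mathbf B$ has the eigenvalues $\lambda_\pm$.

Define $\mathcal C$ by $\hat\ell\wedge d\hat\ell=\mathcal C(b,\bn)\,db\wedge dn_1\wedge dn_2$. Note that
\[
\ell\wedge d\ell=(\p_k\alpha-\p_A\beta)\,db\wedge dk\wedge dA.
\]
Thus, as $n_2\to0$, the functions $\mathcal C(b,k_0,n_2)/n_2$ converge locally uniformly to
\[
\mathcal C_0(b)=(\alpha_1'-2\beta_2)(k)\Big(\frac{\alpha_0(k)}{\alpha_0(k_0)}\Big)^3,
\]
and $\mathcal C_0(b)\geq e^{3b}/8$ for $b\geq0$. The solutions of $\dot b=\mathcal C_0(b)$ starting at $0$ and at $\eta'$ therefore blow up, the second one strictly earlier. At some time before that, they differ by more than $\Delta+3$. Choose $B$ so that both stay below $B-2$ until this time, and let $\mathcal I=[-\frac12,B]$. This determines $k_1$.

Now let $a_0$ be given, and fix $\bn^0=(k_0,n_2^0)$ with $n_2^0>0$ small. Then \eqref{A:states} holds near $\mathcal I\times\{\bn^0\}$, and there $\lambda_\pm$ are not real and $|\p_b\lambda(b,\bn)-1|\leq1/10$.

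A \emph{lift} of a path $\bN$ is a solution of $b'=\vartheta(b,\bN)\cdot\bN'$. Along a suitably oriented circle of radius $r$ through $\bn^0$, a lift changes by $\pi r^2\mathcal C(b,\bn^0)+O(r^3)$. Running many times through a small circle thus approximates the flow of $\mathcal C(\cdot,\bn^0)$. We obtain a smooth path $\bN:\R\to\R^2$, close to $\bn^0$ and constant outside $[0,1]$, with two properties. The lifts starting in $[0,\eta']$ stay in a compact subset of the interior of $\mathcal I$. The lift starting at $\eta'$ ends more than $\Delta+2$ above the lift starting at $0$.

\subsection*{The fixed point problem}
Let $\gamma>0$ be small and $\rho=e^{-1/\gamma}$. We use the variables $s=-\log|T|$ and $\varsigma=X/|T|$, so that
\[
|T|\p_T=\p_s+\varsigma\p_\varsigma,\qquad|T|\p_X=\p_\varsigma.
\]
Let $\cR_j=[-j,1/\gamma+j]\times[-V-j,V+j]$. Thus $\cR_0$ is $\cT$. Let $\chi$ equal $1$ on $\cR_{1/2}$ and be supported inside $\cR_1$, with derivatives bounded independently of $\gamma$. We seek
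\[
\bn=\bN(\gamma s)+\chi\bfm
\]
and $b$, where $\bfm\in C^\infty(\cR_1;\R^2)$ and $b\in C^\infty(\cR_2;\mathcal I)$ satisfy
\begin{equation}\label{I:set}
|\nabla_{s,\varsigma}b|\leq C_1,\qquad\|\bfm\|_{C^1}\leq C_2\gamma.
\end{equation}
We choose $C_1$, then $C_2$, and $\gamma$ last.

The following form of Carleman's estimate \cite{Car} is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:carleman}
Let $\mathcal U\subset\{|x_1|\leq C\}\subset\R^2$ be open. Let $\varrho$ be a complex function with $\|\varrho\|_{W^{1,\infty}}\leq C$ and $|\im\varrho|\geq1/C$, and let $\psi$ be real with $|\nabla\psi|\leq1$. There is an increasing function $\varphi(x_1)$ such that, for all large $\tau$, the operator $\p_1+\varrho\p_2$ has a linear right inverse of norm $O(\tau^{-1/2})$ with respect to $\|e^{\psi-\tau\varphi}\cdot\|_{L^2(\mathcal U)}$. The function $\varphi$ and all constants depend only on $C$.
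\end{lemma}

\subsection*{The elliptic step}
Given $(b,\bfm)$ as in \eqref{I:set}, consider the linear system
\begin{equation}\label{E:m}
\p_s\bfm'+(\mathbf B(b,\bn)+\varsigma)\p_\varsigma\bfm'=-\gamma\bN'(\gamma s)\qquad\text{in $\cR_2$}.
\end{equation}
Multiply by a left eigenvector of $\mathbf B$ and divide by $\lambda_++\varsigma$. We obtain one complex equation as in Lemma~\ref{lem:carleman}, with $(x_1,x_2)=(\varsigma,s)$ and a bounded real-linear term of order zero. For a fixed large $\tau$ this term is absorbed by a Neumann series.

Split the right side into pieces supported in $j\leq s\leq j+1$, solve for each with $\psi=|s-j|$, and add. The sum is $O(\gamma)$ in $L^2$ on every unit square. Interior Schauder estimates give
\[
\|\bfm'\|_{C^{3/2}(\cR_1)}\leq C_2\gamma.
\]
Once $C_2\gamma$ is small, the Lipschitz bound on the coefficients does not involve $C_2$. So this defines $C_2$ in terms of $C_1$, $V$ and $\bN$.

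\subsection*{The hyperbolic step}
Given $\bfm$, the function $\bn$ is defined for $X\in\R$ and $-8\leq T\leq0$. It is constant unless $-1\leq s\leq1/\gamma+1$, and $\nabla_{X,T}\bn=O(\gamma/|T|)$. In this step, implicit constants may depend on $V$ and $C_2$ but not on $\gamma$. The characteristic equations of \eqref{E:hyp} are
\begin{equation}\label{E:char}
\dot X=\lambda(b,\bn),\qquad\dot b=\vartheta(b,\bn)\cdot\dot\bn,\qquad\text{where}\quad\dot\bn=\p_T\bn+\lambda\p_X\bn.
\end{equation}
Along a solution, $\tilde b=b-\vartheta\cdot(\bn-\bN)$ satisfies
\[
\frac{d\tilde b}{ds}=\gamma\,\vartheta(\tilde b,\bN)\cdot\bN'+O(\gamma^2),
\]
where the error vanishes unless $-1\leq s\leq1/\gamma+1$. By Gronwall's inequality, a solution with $b(-8)\in[0,\eta']$ stays within $O(\gamma)$ of the corresponding lift of $\bN$. In particular it stays in $\mathcal I$.

For a variation of \eqref{E:char} we put, following John \cite{John},
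\[
J=\delta X,\qquad q=\delta b-(\vartheta\cdot\p_X\bn)J.
\]
Then $\dot q=\delta\vartheta\cdot\dot\bn-\dot\vartheta\cdot\delta\bn$, and hence
\begin{equation}\label{E:var}
\dot J=(\p_b\lambda)q+O(|\nabla\bn|)J,\qquad\dot q=O(|\nabla\bn|)q+O(|\nabla\bn|^2)J.
\end{equation}
The coefficients are smooth functions of $(b,\bn,\nabla\bn)$ alone. The ratio $Q=|T|q/J$ obeys
\[
\frac{dQ}{ds}=-Q-(\p_b\lambda)Q^2+O(\gamma)Q+O(\gamma^2).
\]
For small $\gamma$, the interval $[-\frac12,1]$ is invariant forward in time, and $[-2,-\frac12]$ is invariant backward in time. Near $T=0$, $q$ is constant and $J$ is affine. We single out two solutions of \eqref{E:var}.
\begin{itemize}
\item The solution $(J_1,q_1)$ equal to $(1,0)$ at $T=-8$ has $Q\in[-\frac12,1]$, and $J_1>0$ on $[-8,0]$.
\item The solution $(J_2,q_2)$ equal to $(0,-1)$ at $T=0$ has $Q\in[-2,-\frac12]$, and $J_2>0>q_2$ on $[-8,0)$.
\end{itemize}

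Fix a smooth nonincreasing function $b_0$ equal to $\eta'$ on $(-\infty,-\rho]$ and to $0$ on $[\rho,\infty)$. For $y\in\R$ we solve \eqref{E:char} with the two-point condition
\[
b(-8)=b_0(y),\qquad X(0)=y.
\]
There is exactly one solution, and it is smooth in $y$. Indeed, for fixed $b(-8)$, the map $X(-8)\mapsto X(0)$ has derivative $J_1(0)>0$ and differs from the identity by a bounded amount. The variation with respect to $y$ is
\begin{equation}\label{E:comb}
(J,q)=\frac{1}{J_1(0)}(J_1,q_1)+\frac{b_0'(y)}{q_2(-8)}(J_2,q_2).
\end{equation}
The first coefficient is positive and the second is nonnegative. So $J>0$ and $-2\leq Q\leq1$. The characteristics therefore foliate the strip, and they define a smooth solution $b'$ of \eqref{E:hyp}. It satisfies $|\p_\varsigma b'|\leq3$ and
\[
\p_sb'=-(\lambda+\varsigma)\p_\varsigma b'+O(\gamma).
\]
Hence $|\nabla_{s,\varsigma}b'|\leq C_1$ on $\cR_2$, where $C_1$ depends only on $V$ and $B$.

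\subsection*{Conclusion}
Fix $\gamma$ small. From now on constants may depend on it.

Bounds for $(b,\bfm)$ in $C^{j+1/2}$ give a bound for $\bfm'$ in $C^{j+3/2}$, by Schauder estimates. A bound for $\bfm$ in $C^{j+3/2}$ gives one for $b'$ in $C^{j+3/2}$. Indeed, $J$ is bounded above and below. By \eqref{E:var} and \eqref{E:comb}, $(J,q)$ is as regular in $(y,T)$ as $b$ and $\nabla\bn$ are along the characteristics, so the claim follows by induction.

We may therefore add to \eqref{I:set} bounds in every $C^{j+1/2}$, chosen inductively, which are reproduced by the two steps. This defines a nonempty compact convex subset of $C^\infty\times C^\infty$. To $(b,\bfm)$ in it we assign all pairs $(b',\bfm')$ in it such that $b'$ is the function constructed above and $\bfm'$ solves \eqref{E:m} on $\cR_1$. This correspondence has nonempty convex values and a closed graph. By the Kakutani--Fan theorem \cite{Fan} it has a fixed point, which solves \eqref{E:ell}--\eqref{E:hyp} on $\cR_{1/2}$.

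At $T=-1$ we have $|b|\leq\eta'+O(\gamma)$. At $T=-\rho$, a point with $\pm X\geq(B+3)\rho$ lies on a characteristic with $\pm y\geq\rho$. There $b$ is within $O(\gamma)$ of the end of the lift starting at $0$, respectively $\eta'$. This yields \eqref{I:big} if $V$ is large in terms of $B$. \qed

\section{Proof of Proposition \ref{prop:exact}}\label{sec:exact}

\subsection*{Approximate solutions}
We use the expansion of Luke \cite{Luke}. Let $U(\theta,\bX)$ be $2\pi$-periodic in $\theta$. The residual of $U(\Theta(\bX)/\e,\bX)$ is the value at $\theta=\Theta/\e$ of
\[
\cF(U,\Theta)=(\Theta_T\p_\theta+\e\p_T)U+(\Theta_X\p_\theta+\e\p_X)(\tfrac12U^2+L_\Theta U),
\]
where
\begin{equation}\label{E:LTheta}
L_\Theta U=\int K(y)\,U\Big(\theta-\frac{\Theta(X,T)-\Theta(X-\e y,T)}{\e},X-\e y,T\Big)dy.
\end{equation}
By \eqref{I:K} and Taylor's formula, $\cF$ has an expansion in $\e$ whose coefficients are local in $\bX$.

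Given smooth functions $\Theta$ and $a$, put
\[
k=\Theta_X,\qquad b=-\Theta_T/k-\sigma(k,a),\qquad U_0=b+\phi(\theta;k,a).
\]
Then $\cF(U_0,\Theta)=O(\e)$, and the second equation of \eqref{E:mod} holds identically. At $\e=0$ the linearization of $\cF$ in $U$ is
\[
\LL_0=k\p_\theta(c(kD_\theta)-\sigma+\phi).
\]
It is elliptic of index zero. Let $R_+Z$ be the pair of coefficients of $\sin\theta$ and $\cos\theta$ in $Z$, and let $R_-(G^1,G^2)=G^1+G^2\cos\theta$. We claim that
\begin{equation}\label{E:grushin0}
(Z,G)\mapsto(\LL_0Z+R_-G,\ R_+Z)\quad\text{is invertible for small $a>0$.}
\end{equation}
Suppose that $\LL_0Z=0$ and $R_+Z=0$. The harmonics of order at least two give $Z=\langle Z\rangle(1+O(a^2))$. The first harmonic then gives $(a+O(a^3))\langle Z\rangle=0$, so $Z=0$. Thus the kernel has dimension at most two. The cokernel contains $1$ and $\phi$, which pair nondegenerately with the range of $R_-$. This proves \eqref{E:grushin0}.

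By \eqref{E:grushin0} and induction, there are unique formal series $U[\Theta,a]=\sum\e^jU_j$ and $G[\Theta,a]=\sum\e^jG_j$ such that
\begin{equation}\label{E:formal}
\cF(U[\Theta,a],\Theta)=\e R_-G[\Theta,a],\qquad R_+U[\Theta,a]=(0,a).
\end{equation}
Each coefficient is a smooth function of finitely many derivatives of $(\nabla\Theta,a)$.

On the $j$-th harmonic, $(\Theta_X\p_\theta+\e\p_X)L_\Theta$ acts as
\[
i\omega(jk)+\e\big(\omega'(jk)\p_X+\tfrac12(\omega'(jk))_X\big)+O(\e^2).
\]
Hence, up to $O(\e^2)$,
\begin{align*}
\langle\cF\rangle&=\e\p_T\langle U_0\rangle+\e\p_X\langle U_0+\tfrac12U_0^2\rangle,\\
\langle U\cF\rangle&=\e\p_T\langle\tfrac12U_0^2\rangle+\e\p_X\langle\tfrac13U_0^3+\tfrac12U_0\,\omega'(kD_\theta)U_0\rangle.
\end{align*}
The first line is $\e$ times the left side of the equation for $b$ in \eqref{E:mod}. By \eqref{E:flux}, the second is $\e b$ times that left side plus $\e k$ times the left side of the equation for $A$. So $G_0$ is an invertible matrix applied to these two left sides.

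The given solution of \eqref{E:mod} thus provides $(\Theta^0,a^0)$ with $G_0=0$ on a convex neighborhood of $\cT$. Let $\cM(\psi,a')$ be the linearization of $G_0$ there. It has order two in $\psi$ and order one in $a'$. It arises from the linearization of \eqref{E:mod} by solving the second equation with a potential. Hence the determinant of its principal symbol is a nonzero multiple of
\begin{equation}\label{E:det}
(\zeta_2+\lambda\zeta_1)(\zeta_2+\lambda_+\zeta_1)(\zeta_2+\lambda_-\zeta_1),
\end{equation}
where $\zeta$ is dual to $(X,T)$.

\begin{lemma}\label{lem:M}
For smooth $F$, the equation $\cM(\psi,a')=F$ has a smooth solution near any compact subset of this convex neighborhood.
\end{lemma}

\begin{proof}
It suffices to solve the linearization of \eqref{E:mod} with an arbitrary smooth right side. When the second component of the right side vanishes, the second equation provides $\psi$. Expanding in eigenvectors, we are led to
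\[
(\p_T+\lambda\p_X)q=\chi\cdot(f_1+l_1(q,w)),\qquad(\p_T+\lambda_+\p_X)w=f_2+l_2(q,w).
\]
Here $q$ is real, $w$ is complex, the $l_j$ are real-linear of order zero, and the cutoff $\chi$ equals $1$ near the compact set.

Solve the first equation forward in $T$ from zero data. This gives $q=q_0+\mathcal Vw$ with $q_0$ smooth. The Volterra operator $\mathcal V$ is bounded in the norm $\|e^{-\tau\varphi(T)}\cdot\|_{L^2}$ uniformly in $\tau$, because $\varphi$ increases. Lemma~\ref{lem:carleman} with $x_1=T$ and a Neumann series then solve the second equation in $L^2$, on a neighborhood of $\supp\chi$. If $w\in H^j_{\rm loc}$ then $q\in H^j_{\rm loc}$, and $w\in H^{j+1}_{\rm loc}$ by ellipticity. So the solution is smooth.
\end{proof}

Substitute $(\Theta,a)=\sum\e^j(\Theta^j,a^j)$ into $G=0$. At order $j$ this is an equation for $\cM(\Theta^j,a^j)$, which we solve by Lemma~\ref{lem:M}. All the terms can be defined on one neighborhood of $\cT$.

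Extend $\Theta^0_X$ and $a^0$ to $\R^2$ by convex combination with constants, and extend $\Theta^0$ by integration in $X$. Cut off the higher terms and take Borel sums. We obtain $\Theta(\bX;\e)$ and $U(\theta,\bX;\e)$, smooth up to $\e=0$, with all derivatives of $\nabla\Theta$ and $U$ bounded. They satisfy $\cF=O(\e)$ everywhere, and $\cF=O(\e^\infty)$ with all derivatives on an open set $\mathcal O\supset\cT$ where \eqref{A:states} holds. Put
\[
u^a=U(\Theta/\e,\bX;\e),\qquad\mathsf c=-\Theta_T/\Theta_X,\qquad\mathsf m=\mathsf c-u^a.
\]
For small $a_0$ and $\e$ we have, on all of $\R^2$,
\begin{equation}\label{I:m}
\mathsf m\geq\tfrac12c(k_1),\qquad(\p_t+\mathsf c\p_x)\mathsf m=O(\e),\qquad\p_x\mathsf c=O(\e),\qquad|\p_xu^a|\leq\tfrac12.
\end{equation}

Let
\[
\cL z=\p_tz+\p_x(u^az+Lz),\qquad P=-\cL^*=\p_t+(u^a+L)\p_x.
\]
Note that $\p_xP=\cL\p_x$. Fix a compact $\cT_1\subset\mathcal O\cap\{-2<T<0\}$ which contains $\cT$ in its interior. We write $L^2H^r$ for $L^2_tH^r_x$, and we identify sets in the slow and the fast variables.

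\begin{lemma}\label{lem:linear}
If $a_0$ is small in terms of $B$ and $k_1$, then there is $N$ such that
\[
\|w\|_{L^2H^1}\leq\e^{-N}\|Pw\|_{L^2H^1}
\]
for all small $\e$ and all smooth $w$ supported in $\cT_1$.
\end{lemma}

We prove the lemma in Section~\ref{sec:linear}. By duality, it gives a linear map $f\mapsto z_1$ on $L^2H^{-1}$, of norm at most $\e^{-N}$, such that $\cL z_1=f$ in the interior of $\cT_1$. To use it in a quasilinear problem, we first damp the low frequencies and then cancel the damping.

\subsection*{A damped equation}
Let $\Pi=\pi(\e^2D_x)$, where $\pi\in C_c^\infty(\R)$ is real, even, and equal to $1$ on $[-1,1]$. Let $\cD=M\Pi^2$, with $M$ a large constant. For $-2/\e\leq t\leq0$, let $Sg$ be the solution of $(\cL+\cD)z=g$ with zero initial datum.

Let $-2\leq r\leq m+1$ and $y=\langle D_x\rangle^rz$. By symbolic calculus,
\[
\p_ty+u^a\p_xy+(r+1)(\p_xu^a)y+L\p_xy+\cD y=\langle D_x\rangle^rg+R_{-1}y,
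\]
where $R_{-1}$ has order $-1$ uniformly in $\e$. By \eqref{I:m}, $(\p_t+u^a\p_x)\mathsf m=\mathsf m\,\p_xu^a+O(\e)$. The commutator of $\mathsf m^{2r+1}$ with $L\p_x$ has order $-1/2$, and its commutator with $\Pi$ is $O(\e^2)$. Thus
\begin{multline*}
\frac d{dt}\int\mathsf m^{2r+1}y^2\,dx\leq C(\e+M\e^2)\|y\|_{L^2}^2+C\|y\|_{H^{-1/4}}^2\\
-\frac MC\|\Pi y\|_{L^2}^2+C\|g\|_{H^r}\|y\|_{L^2}.
\end{multline*}
Moreover $\|y\|_{H^{-1/4}}^2\leq\|\Pi y\|_{L^2}^2+\e\|y\|_{L^2}^2$. For large $M$ we obtain
\begin{equation}\label{I:S}
\|Sg\|_{L^\infty H^r}\leq C\e^{-1/2}\|g\|_{L^2H^r}.
\end{equation}

Let $\mathcal X=L^2H^{m+1}$. Let $r^a$ be the residual of $u^a$ multiplied by a cutoff which is supported in $\mathcal O$ and equals $1$ on $\cT$. Then $\|r^a\|_{\mathcal X}=O(\e^\infty)$. Consider
\begin{equation}\label{E:damped}
(\cL+\cD)z+z\p_xz=g-r^a,\qquad z|_{t=-2/\e}=0.
\end{equation}
The quadratic term adds $C\|z\|_{H^{m+1}}^3$ to the energy inequality. So, for $\|g\|_{\mathcal X}\leq\e^3$, the solution $z=z(g)$ exists up to $t=0$ and
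\[
\|z\|_{L^\infty H^{m+1}}\leq C\e^{-1/2}\|g-r^a\|_{\mathcal X}.
\]
The same inequality with $r=0$, applied to differences, gives
\[
\|z(g)-z(g')\|_{L^\infty L^2}\leq C\e^{-1/2}\|g-g'\|_{\mathcal X}.
\]
The residual of $u^a+z$ equals $g-\cD z$ on $\cT$. Hence it vanishes there if
\begin{equation}\label{E:g}
(1-\cD S)g=-\cD S\big(r^a+z(g)\p_xz(g)\big)\qquad\text{on $\cT$}.
\end{equation}

\subsection*{Cancelling the damping}
We claim that there is a linear operator $\mathcal G$ on $\mathcal X$, with norm bounded by a power of $1/\e$, such that $(1-\cD S)\mathcal Gf=f$ on $\cT$.

Take cutoffs $\chi_1(\bX)$ and $\chi_2(\bX)$ supported in the interior of $\cT_1$, with $\chi_2=1$ near $\cT$ and $\chi_1=1$ near $\supp\chi_2$. Let $\mathcal J$ be a compactly supported mollifier in $x$ at scale $\e^n$. Given $f\in\mathcal X$, take $z_1$ as above and put $z_2=[\cL,\chi_1]z_1\in L^2H^{-1}$. By \eqref{I:K}, $\chi_2z_2$ is exponentially small. Define
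\[
g_1=\chi_1f+\cD(\chi_1z_1)+z_2,\qquad g=\chi_1f+\cD(\chi_1z_1)+\mathcal J((1-\chi_2)z_2).
\]
Then $Sg_1=\chi_1z_1$. The map $f\mapsto g$ is polynomially bounded on $\mathcal X$, and
\[
\|g_1-g\|_{L^2H^{-2}}\leq C\e^{n-N}\|f\|_{\mathcal X}.
\]
On $\cT$ we have $(1-\cD S)g=f+\cD S(g_1-g)$. Since $\cD$ maps $H^{-2}$ to $H^{m+1}$ with norm $O(\e^{-2m-6})$, \eqref{I:S} shows that $f\mapsto\cD S(g_1-g)$ has norm at most $1/2$ on $\mathcal X$ when $n$ is large. A Neumann series proves the claim.

It is now enough to find a fixed point of
\[
g\mapsto-\mathcal G\cD S\big(r^a+z(g)\p_xz(g)\big).
\]
The operator $\mathcal G\cD S$ is polynomially bounded from $L^2H^{-1}$ to $\mathcal X$. So for large $N'$ this map is a contraction of the ball of radius $\e^{N'}$ in $\mathcal X$. Its fixed point solves \eqref{E:g}. The function $\tilde u=u^a+z(g)$ then satisfies (i) and (ii), because $z$, $g$ and $\cD z$ are bounded by high powers of $\e$, while the residual of $u^a$ is $O(\e)$. \qed

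\section{Proof of Lemma \ref{lem:linear}}\label{sec:linear}

Suppose that the lemma fails. Then, along a sequence $\e\to0$, there are functions $w$ supported in $\cT_1$ with
\[
\|w\|_{L^2H^1}=1,\qquad\|Pw\|_{L^2H^1}=O(\e^\infty).
\]
A family is \emph{tempered} if its norm is bounded by a power of $1/\e$, and \emph{negligible} if its norm is $O(\e^\infty)$. We write $\equiv$ for equality up to negligible terms. We shall show that $w$ is negligible.

We use semiclassical pseudodifferential operators in $\bX$, with $\zeta$ the symbol of $\e D_\bX$, and we write $\WF$ for the semiclassical wave front set at finite $\zeta$. We need the symbolic calculus and elliptic parametrices for operator-valued symbols \cite{DiS,GMS}. We also need propagation of singularities \cite[Chapter~12]{Z}: \emph{let $Q$ be scalar with real principal symbol $p$, let $v$ be tempered, and let $\WF(Qv)$ miss an open set. Then, in that set, $\WF(v)$ lies in $\{p=0\}$ and is invariant under the Hamilton flow of $p$.}

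\subsection*{The two-scale operator}
The lifting and reduction in this step follow G\'erard, Martinez and Sj\"ostrand \cite{GMS}. The \emph{lift} of $w$ is
\[
W=\sum_je^{ij\theta}W_j,\qquad W_j=e^{-ij\Theta/\e}w.
\]
It is tempered in $L^2(\R^2;H^{-1}_\theta)$. Pairing $W$ with $Z(\theta,\bX)$ amounts to pairing $w$ with $Z(\Theta/\e,\bX)$. So if $\LL$ is the linearization of $\cF$ in $U$, then $\LL^*W$ is the lift of $-Pw$, and
\[
\LL^*W\equiv0.
\]

On bounded sets of $\zeta$, $\LL$ is a pseudodifferential operator whose symbol is smooth in $(\bX,\zeta,\e)$ with values in $\mathcal B(H^{r+1}_\theta,H^r_\theta)$, for every $r$. To see this for $L_\Theta$, take the shift of $\theta$ in \eqref{E:LTheta} as the variable of integration. The symbol becomes a convolution in $\theta$. Its kernel and all derivatives of the kernel in $(\bX,\zeta,\e)$ are integrable, by \eqref{I:K}.

Put $\kappa=\zeta_1$ and $\Omega=-\zeta_2-(b+\omega'(k))\kappa$. The principal symbol of $\LL$ is $i\mathbf H$, where
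\[
\mathbf H=-\Omega-\omega'(k)\kappa-\sigma kD_\theta+\omega(\kappa+kD_\theta)+(\kappa+kD_\theta)\phi.
\]
The matrix of $\mathbf H$ in the basis $e^{ij\theta}$ is real. Conjugation by $e^{i\theta}$ translates $\zeta$ by $\nabla\Theta^0$. We call $\mathbb Z\nabla\Theta^0(\bX)$ the \emph{lattice}.

Suppose that $R_\pm$ have finite rank, and that $i\mathbf H$ bordered by $R_\pm$ is invertible at some $(\bX,\zeta)$. Microlocally near this point there is a parametrix
\[
\begin{pmatrix}\LL&R_-\\R_+&0\end{pmatrix}^{-1}=\begin{pmatrix}E&E_+\\E_-&E_0\end{pmatrix}.
\]
The identities $\LL E+R_-E_-=1$, $\LL E_+=-R_-E_0$ and $E_-\LL=-E_0R_+$ give, microlocally,
\begin{equation}\label{E:reduce}
W\equiv E_-^*R_-^*W,\qquad E_0^*R_-^*W\equiv0,\qquad\LL^*E_-^*\equiv-R_+^*E_0^*.
\end{equation}

\subsection*{The reduction near $\zeta=0$}
By \eqref{E:grushin0}, near $\zeta=0$ we may use the operators $R_\pm$ of Section~\ref{sec:exact}. We identify $E_0$.

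Let $\psi,a'\in C_c^\infty(\mathcal O)$. Differentiate \eqref{E:formal} in the direction $(\psi,a')$, and let $\delta U$ and $G'$ be the variations of $U$ and $G$. A change of $\Theta$ by $\psi$ is equivalent to a shift of $\theta$ by $\psi/\e$, and $\cF=O(\e^\infty)$. Therefore $Z=\delta U+\e^{-1}\psi\,\p_\theta U$ satisfies
\[
\LL Z\equiv\e R_-G',\qquad R_+Z=(-a\psi/\e,\ a').
\]
Applying $E_-$, we find that the operator $\mathcal E=\e^{-1}E_0\diag(a/\e,-1)$ obeys
\begin{equation}\label{E:EM}
\mathcal E(\psi,a')=\cM(\psi,a')+O(\e).
\end{equation}
Since $\psi$ and $a'$ are arbitrary, this determines the beginning of the Taylor series of the symbol of $E_0\diag(a,-1)$ at $(\zeta,\e)=0$. The first column vanishes to second order and the second column to first order. Their leading Taylor polynomials, after the substitution $\zeta=\e\xi$, are $\e^2$ and $\e$ times the columns of the symbol of $\cM$.

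At $\e=0$ the first column is real and the second is imaginary. This is because $\mathbf H$, $R_-$ and $\diag(-i,1)R_+$ have real matrices.

\subsection*{The real characteristic set}
The next lemma concerns only the periodic wave with parameters $(k,a)$.

\begin{lemma}\label{lem:bloch}
Given $R$, $B$ and $k_1$, the following holds under \eqref{A:states} if $a_0$ is small. Let $\zeta$ be real and not in the lattice, with $|\zeta|\leq R$. Then either $\mathbf H$ is invertible, or its kernel is one-dimensional and $\p_\kappa\mathbf H$ does not map the kernel into the range of $\mathbf H$. Here $\p_\kappa$ is taken at fixed $\Omega$.

Moreover, for $a$ bounded below and $\zeta$ sufficiently small, $\mathbf H$ is singular only on a smooth curve $\Omega=\kappa v_*(\kappa;k,a)$, and $v_*\neq0$.
\end{lemma}

\begin{proof}
At $a=0$, $\mathbf H$ is diagonal with entries
\[
d_j=\omega(\kappa+jk)-j\omega(k)-\omega'(k)\kappa-\Omega.
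\]
For $n\geq1$, the function $\omega(\xi+nk)-\omega(\xi)$ is symmetric about $\xi=-nk/2$ and strictly decreasing to the right of this point. Its maximum $2\omega(nk/2)$ is less than $n\omega(k)$ if $n\geq3$. So it equals $n\omega(k)$ only if $n=1$ and $\xi\in\{0,-k\}$, or $n=2$ and $\xi=-k$. Hence two of the $d_j$ vanish together only on the lattice. Also $\p_\kappa d_j=0$ only if $\kappa+jk=\pm k$, and then $d_j=0$ only on the lattice. By compactness and perturbation, the assertion holds for small $a$ outside any fixed neighborhood of the lattice.

It remains to treat $(\kappa,\Omega,a)$ near $0$. Eliminate the harmonics $|j|\geq2$, and let $\mathfrak d(\kappa,\Omega,a)$ be the determinant of the remaining $3\times3$ matrix. It is real and analytic. It is even in $a$, by the shift $\theta\mapsto\theta+\pi$, and odd in $(\kappa,\Omega)$, by the reflection of $\theta$.

For $a\neq0$ and $\zeta$ near $0$, $\mathfrak d$ is a nonvanishing multiple of the determinant of the principal symbol of $E_0$. By \eqref{E:EM}, applied to a constant state, $\mathfrak d$ vanishes to third order at $\zeta=0$, and its cubic part is a multiple of \eqref{E:det}. Thus, with $v=\Omega/\kappa$,
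\[
\mathfrak d=\kappa^3F(v,\kappa^2,a^2),
\]
where $F$ is analytic. From $\mathfrak d=d_{-1}d_0d_1$ at $a=0$ we get
\[
\mathfrak d=\Omega^2(\nu\kappa-\Omega)+O\big(|\zeta|^3(|\zeta|^2+a^2)\big).
\]
So at a real zero $\zeta\neq0$, $v$ is close to $\nu$ or to $0$.

Near $v=\nu$ the function $F$ has a simple zero $v_*$, and there $\p_\kappa\mathfrak d\neq0$. Near $v=0$, the Weierstrass theorem writes $F$ as a nonvanishing multiple of $(v-v_0)^2-\Gamma$. Here $v_0$ and $\Gamma$ are analytic in $(\kappa^2,a^2)$ and vanish at the origin. The product $d_{-1}d_1$ and \eqref{E:speeds} give
\[
\Gamma=\tfrac14\omega''(k)^2\kappa^2+\omega''(k)(g-k^2/\nu)\frac{a^2}{4k}+O\big((\kappa^2+a^2)^2\big).
\]
The coefficient of $a^2$ is negative. At a real zero we have $\Gamma\geq0$, hence $a=O(|\kappa|)$, $v_0=O(\kappa^2)$ and $v=O(|\kappa|)$. Consequently
\[
(\kappa\p_\kappa-v\p_v)\big((v-v_0)^2-\Gamma\big)=-2(v-v_0)^2-\tfrac12\omega''(k)^2\kappa^2+O(|\kappa|^3)<0.
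\]
So again $\p_\kappa\mathfrak d\neq0$ at fixed $\Omega$. A simple zero of $\mathfrak d$ is equivalent to the first assertion. The second assertion follows because the zeros near $v=0$ require $|\kappa|\geq a/C$.
\end{proof}

We shall fix $R$ below in terms of $B$ and $k_1$ alone. Choose a smooth function $Y$ near $\cT_1$ with
\[
\p_TY+(b+\omega'(k))\p_XY=0,\qquad\p_XY>0.
\]
Differentiation in $\zeta$ along $\nabla Y$ is then a multiple of $\p_\kappa$ at fixed $\Omega$.

At a point off the lattice with $|\zeta|\leq R$ where $\mathbf H$ is singular, border $\mathbf H$ by real vectors spanning its kernel and cokernel. Then $-iE_0$ is scalar, its principal symbol $p$ is real, and $\{p,Y\}\neq0$ by Lemma~\ref{lem:bloch}. By \eqref{E:reduce} and propagation of singularities:
\begin{equation}\label{S:prop}
\parbox{0.85\textwidth}{\emph{through each point of $\WF(W)$ off the lattice with $|\zeta|\leq R$ passes a bicharacteristic contained in $\WF(W)$, along which $Y$ is strictly monotone.}}
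\end{equation}

\subsection*{Removing the nonzero frequencies}
From now on $R_\pm$, $E_-$ and $E_0$ refer to the reduction near $\zeta=0$. Fix $\delta>0$ so small that this reduction and the last assertion of Lemma~\ref{lem:bloch} hold for $|\zeta|\leq2\delta$, and $2\delta<k_0/8$. Let $\chi(\zeta)$ be supported in $|\zeta|<\delta$ and equal $1$ near $0$. Put
\[
\sw=\chi(\e D_\bX)R_-^*W,\qquad W^\flat=E_-^*\sw,\qquad w^\flat=W^\flat|_{\theta=\Theta/\e},\qquad w^\sharp=w-w^\flat.
\]
Since $\sw$ is negligible away from $\cT_1$, we may cut it off to a compact subset of $\mathcal O$. The functions $W^\flat$ and $w^\flat$ are tempered in every Sobolev space. Note that
\begin{equation}\label{E:sums}
w^\flat=\sum_je^{ij\Theta/\e}W_j^\flat,\qquad\text{and its lift is}\quad\sum_je^{ij(\theta-\Theta/\e)}W^\flat.
\end{equation}
In each sum the $j$-th term is microlocalized within $\delta$ of $\pm j\nabla\Theta^0$. On bounded sets of $\zeta$ the tails of both sums are negligible, by integration by parts in $X$.

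Call a point $\bX$ \emph{good} if, over some neighborhood of it, $w^\sharp$ is negligible in $L^2H^1$ and $\WF(\sw)\subset\{\zeta=0\}$. By \eqref{E:sums}, over good points $\WF(W)$ lies in the lattice. Points outside $\cT_1$ are good. We claim that every point is good. If not, let $\bX_0$ maximize $Y$ on the compact set of remaining points, and let $Y_0=Y(\bX_0)$.

\emph{Bounded frequencies.} By \eqref{S:prop}, the part of $\WF(W)$ over $\bX_0$ with $|\zeta|\leq R$ lies in the lattice.

Suppose that $(\bX_n,\zeta_n)\in\WF(W)$, with $\bX_n\to\bX_0$ and $0<|\zeta_n|\leq\delta$. Then $\zeta_n\to0$. The bicharacteristics through these points are those of the smooth symbol $\Omega-\kappa v_*$. Its flow preserves $\{\zeta=0\}$, and in a fixed short time, forward or backward, it carries $(\bX_0,0)$ into $\{Y>Y_0\}$. So it carries $(\bX_n,\zeta_n)$ to a point of $\WF(W)$ with $Y>Y_0$ and $\zeta$ small and nonzero. This is impossible.

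Therefore, near $\bX_0$, $\WF(\sw)\subset\{\zeta=0\}$, and $W^\flat\equiv W$ microlocally at $\zeta=0$. By \eqref{E:reduce}, $E_0^*\sw$ and $\LL^*W^\flat$ are negligible near $\bX_0$. Hence $Pw^\sharp$ is negligible in $L^2H^1$ near $\bX_0$.

Moreover, $\WF(w^\sharp)$ has no point with $|\zeta|\leq R$ near $\bX_0$. Indeed, off the lattice both $w=W_0$ and $w^\flat$ are microlocally negligible. At $j\nabla\Theta^0$ we have
\[
w^\flat\equiv e^{ij\Theta/\e}W_j^\flat\equiv e^{ij\Theta/\e}W_j=w.
\]

\emph{High frequencies.} Norms and inner products in this step are those of $L^2(dx\,dt)$. Let $z=\p_xw^\sharp$. It is tempered, it is locally negligible where $Y>Y_0$, and $\cL z$ is negligible near $\bX_0$.

Normalize $\p_XY(\bX_0)=1$. Let $\varphi\in C_c^\infty(\R^2)$ equal $Y-Y_0-|\bX-\bX_0|^2$ near $\bX_0$. Let $\chi_0$ be a cutoff to a small neighborhood of $\bX_0$. On $\supp\nabla\chi_0\cap\{Y\leq Y_0\}$ we have $\varphi<-2\delta_1$ for some $\delta_1>0$. Away from this set, $\cL(\chi_0z)$ is negligible. Put
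\[
\tau=n\log(1/\e),\qquad v=e^{\tau\varphi}\chi_0z,\qquad f=e^{\tau\varphi}\cL(\chi_0z).
\]
Then $\|f\|=O(\e^{2n\delta_1-C})$, with $C$ independent of $n$. The operator $L\p_x$ has the kernel $K'$, and $-yK'(y)$ has the Fourier transform $\omega'$. So by \eqref{I:K},
\begin{equation}\label{E:conj}
f=\cL v-\e\tau\big(\varphi_T+\varphi_X(u^a+\omega'(D_x))\big)v+O(\e^2\tau^2\|v\|).
\end{equation}

Let $\mathcal H=\mathsf m-L$, so that $\cL v=\p_tv+\p_x(\mathsf cv)-\p_x\mathcal Hv$. Integrating by parts, and using \eqref{I:m} and $\|[L\p_x,\mathsf c]\|=O(\e)$, we find that
\[
\re(\cL v,\mathcal Hv)=O(\e)\|v\|^2.
\]
At $\bX_0$ we have $\varphi_X=1$ and $\varphi_T+u^a\varphi_X=\phi-\omega'(k)+O(\e)$. Hence, if $a_0$ and the support of $\chi_0$ are small,
\begin{multline}\label{I:flux}
-\re\big((\varphi_T+\varphi_X(u^a+\omega'(D_x)))v,\mathcal Hv\big)\\
\geq c_1\|v\|^2-C_1\|v\|\,\|\langle D_x\rangle^{-1/2}v\|,
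\end{multline}
where $c_1,C_1>0$ depend only on $k_1$.

To estimate the last norm, divide the frequency plane into three regions. The region $|D_x|\geq R_1$ contributes at most $R_1^{-1/2}\|v\|$. On the region $|D_x|\leq R_1$, $|D_t|\geq R_2$ we use $\p_tv=\cL v-\p_x(u^av+Lv)$ and \eqref{E:conj}. This region contributes at most
\[
R_2^{-1}\big(\|f\|+(B+3)R_1\|v\|\big).
\]
Choose $R_1$ and then $R_2$, depending only on $B$ and $k_1$, so that the two coefficients of $\|v\|$ add up to less than $c_1/(2C_1)$. Now fix $R=R_1+R_2+1$. The remaining region contributes a negligible amount. Indeed, $\WF(\chi_0z)$ misses $\{|\zeta|\leq R\}$, and multiplication by $e^{\tau\varphi}$ does not enlarge wave front sets.

Pair \eqref{E:conj} with $\mathcal Hv$ and use \eqref{I:flux}. Since $\tau\to\infty$ and $\e\tau\to0$, we get
\[
\e\|v\|\leq C\|f\|+O(\e^\infty).
\]
On the neighborhood of $\bX_0$ where $\chi_0=1$ and $\varphi>-\delta_1$, it follows that $z=O(\e^{n\delta_1-C-1})$ for every $n$.

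Thus $\p_xw^\sharp$ is negligible near $\bX_0$, and so is $\p_tw^\sharp=Pw^\sharp-(u^a+L)z$. Since $\WF(w^\sharp)$ misses $\zeta=0$ there, $w^\sharp$ itself is negligible near $\bX_0$. So $\bX_0$ is good, a contradiction. This proves the claim.

\subsection*{Removing the zero frequency}
We now know that $w\equiv w^\flat$, that $\WF(\sw)\subset\{\zeta=0\}$, and that $\mathcal E^*\sw$ is negligible. It remains to show that $\sw$ is negligible. In this step, Sobolev norms and the classes $S^j=S^j_{1,0}$ refer to $\bX$ and its ordinary dual variable $\xi=\zeta/\e$.

Let $\delta_2>0$ be small. Cut off the symbol of $\mathcal E-\cM$ to $|\e\xi|\leq\delta_2$, which changes $\mathcal E^*\sw$ negligibly. By the Taylor expansion that follows \eqref{E:EM}, the columns of the cut-off symbol are $O(\delta_2)$ in $S^2$ and in $S^1$, respectively, for $\e\leq\delta_2$. Thus
\[
\mathsf Q=\diag(\langle D\rangle^{-1},1)\,\mathcal E^*
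\]
is of order one uniformly in $\e$, and $\mathsf Q\sw$ is negligible. Modulo a bounded set in $S^0$, its symbol is obtained from the symbol of $E_0$ at $\e=0$. So it has one real and one imaginary row.

Multiplying by the cofactor matrix and by $i$, we obtain an operator $\mathsf P$ with $\mathsf P\sw$ negligible. Its symbol is $p$ times the identity plus a bounded family in $S^1$, where $p\in S^2$ is real. Up to $O(\delta_2)$ in $S^2$, $p$ is a nonzero multiple of $\langle\xi\rangle^{-1}$ times \eqref{E:det} evaluated at $\xi$. The three roots are distinct. So if $\delta_2$ is small, then $p'=\p_{\xi_2}p$ satisfies
\begin{equation}\label{I:pt}
\langle\xi\rangle^{-1}|p|+|p'|\geq\langle\xi\rangle/C\qquad\text{for large $|\xi|$},
\end{equation}
uniformly in $\e$.

We claim that, with $C$ independent of $\e$,
\begin{equation}\label{I:reg}
\|\sw\|_{H^1}\leq C(\|\mathsf P\sw\|_{L^2}+\|\sw\|_{L^2}).
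\end{equation}
Let $\tau$ be a constant and $v=e^{\tau T}\sw$, where the exponential is made constant for large $|T|$. Conjugation by $e^{\tau T}$ adds $i\tau p'$ to the symbol, modulo $S^0$. Since $pp'$ is real,
\[
\im\big(e^{\tau T}\mathsf P\sw,\ p'(\bX,D)v\big)\geq\tau\|p'(\bX,D)v\|_{L^2}^2-C\|v\|_{H^1}^2-C_\tau\|v\|_{H^1}\|v\|_{L^2}.
\]
By \eqref{I:pt} and ellipticity,
\[
\|v\|_{H^1}\leq C\|p'(\bX,D)v\|_{L^2}+C_\tau(\|\mathsf P\sw\|_{L^2}+\|\sw\|_{L^2}).
\]
Taking $\tau$ large gives \eqref{I:reg}.

If $\sw$ is not negligible, then along a subsequence $\|\sw\|_{L^2}$ exceeds a power of $\e$. By \eqref{I:reg} and Rellich's theorem, a subsequence of $\sw/\|\sw\|_{L^2}$ converges in $L^2$ to some $\sw_\infty\neq0$ with compact support in $\mathcal O$. By \eqref{E:EM}, $\sw_\infty$ is orthogonal to $\cM(\psi,a')$ for all smooth $(\psi,a')$. Lemma~\ref{lem:M} then forces $\sw_\infty=0$, which is absurd.

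Hence $\sw$, $w^\flat$ and $w$ are negligible. This contradicts $\|w\|_{L^2H^1}=1$. \qed

\appendix
\section{Proofs of three lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:drop}]
Let
\[
\Psi(x,l,t)=\int_x^{x+l}u\,dy-\int_{x-l}^xu\,dy,\qquad\delta_l^2f=f(\cdot+l)+f(\cdot-l)-2f.
\]
Let $\dot x=u(x,t)$, let $l=l(t)$, and put $d_\pm=u(x\pm l,t)-u(x,t)$. By \eqref{E:W},
\begin{equation}\label{E:Psi}
\frac{d\Psi}{dt}=\dot l(d_+-d_-)-\tfrac12(d_+^2+d_-^2)-\delta_l^2Lu\leq\dot l^2+|\delta_l^2Lu|.
\end{equation}
Let
\[
N(t)=1+\sup\{|u(x,t')-u(y,t')|:t'\leq t,\ |x-y|\leq1\}.
\]
By \eqref{I:K}, $|\delta_l^2Lu|\leq Cl^{1/2}N$ for $l\leq1$.

Fix $t$ and $l\leq1$, and put $\tau=l^{3/4}N(t)^{-1/2}$. If $\tau\leq t$, integrate \eqref{E:Psi} over $[t-\tau,t]$, with the length growing linearly from $0$ to $l$. If $\tau>t$, integrate over $[0,t]$ with constant length, and use $\Psi\leq\Lambda l^2$ at time $0$. In both cases
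\begin{equation}\label{I:Psi}
\Psi(x,l,t)\leq CN^{1/2}l^{5/4}.
\end{equation}
The means of $u$ over $[x,x+2l]$ and $[x,x+l]$ differ by $\Psi(x+l,l,t)/(2l)$, and similarly to the left of $x$. Summing over dyadic $l$ gives
\[
\int_x^{x+1}u\,dy-CN^{1/2}\leq u(x,t)\leq\int_{x-1}^xu\,dy+CN^{1/2}.
\]
The $L^2$ norm is conserved, so $N\leq1+2\|u_0\|_{L^2}+CN^{1/2}$. Thus $N$ and $u$ are bounded on $[0,T_*)$.

Next,
\[
\frac d{dt}\int(\p_x^2u)^2dx=-5\int\p_xu\,(\p_x^2u)^2dx.
\]
If $\p_xu$ were bounded below on a finite interval $[0,T_*)$, the $H^2$ norm would stay bounded and the solution would continue. So $T_*<\infty$ implies breaking.

Let $T_*=\infty$, and replace $N$ by its supremum over all time. Integrating \eqref{E:Psi} over $[t,t+\tau]$, with the length shrinking linearly to $0$, shows that \eqref{I:Psi} also holds for $-\Psi$. Hence, on any interval of length at most one, the values of $u$ at both ends are within $CN^{1/2}$ of its mean. So $N\leq1+CN^{1/2}$, which proves \eqref{I:osc}.

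Since $\int K=1$, \eqref{I:osc} implies $|Lu-u|\leq C$. Hence $|\delta_l^2Lu|\leq|d_+|+|d_-|+C$ for every $l>0$. With $\dot l=-1$, the identity in \eqref{E:Psi} gives $d\Psi/dt\leq C$. Integrating over $[t,t+l]$ yields $-\Psi(x,l,t)\leq Cl$, which is \eqref{I:drop}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cone}]
Let $v=u-\tilde u$ and $\psi=V|t|-|x|$. Then
\[
\dot E=-VE+\int e^\psi\big((\psi_x\tilde u-\p_x\tilde u)v^2+\tfrac23\psi_xv^3-2vL\p_xv-2vr\big)dx.
\]
Since $K'$ is odd,
\[
2\int e^\psi vL\p_xv\,dx=\iint K'(x-y)\big(e^{\psi(x)}-e^{\psi(y)}\big)v(x)v(y)\,dx\,dy.
\]
This is at most $CE$ in absolute value, because $|K'(y)|\sinh(|y|/2)$ is integrable.

Suppose that $E\leq1$. Every point with $\psi\geq0$ belongs to a unit interval on which $\psi\geq0$. By \eqref{I:osc}, $|v|\leq C$ where $\psi\geq0$, and $|v|\leq C(1+|\psi|)$ elsewhere. The same bounds hold for $\tilde u$. Moreover $r$ is supported in $\{\psi\leq0\}$. Hence
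\[
\dot E\leq-VE+C'+2\|r\|_{L^\infty}^2,
\]
with $C'$ depending only on $\Lambda$ and $B$. If $V\geq8C'$, this gives $E\leq\frac12+\frac18+\frac14$ for as long as $E\leq1$. The lemma follows by continuity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:carleman}]
Let $\varphi=e^{Mx_1}$, $\bar\varrho=\varrho_1+i\varrho_2$ and $v\in C_c^\infty(\mathcal U)$. Write
\[
e^{\tau\varphi}(\p_1+\bar\varrho\p_2)e^{-\tau\varphi}=\mathsf A+\mathsf S,\qquad
\mathsf A=\p_1+\varrho_1\p_2,\qquad\mathsf S=i\varrho_2\p_2-\tau\varphi'.
\]
Integration by parts gives
\[
2\re(\mathsf Av,\mathsf Sv)\geq\int\big(\tau(\varphi''-C\varphi')|v|^2-C|v||\nabla v|\big).
\]
Since $|\varrho_2|\geq1/C$, we have $|\nabla v|\leq C(|\mathsf Av|+|\mathsf Sv|+\tau\varphi'|v|)$. Therefore
\[
\|(\mathsf A+\mathsf S)v\|^2\geq\int(\tau\varphi''-C\tau\varphi'-C)|v|^2\geq\frac\tau{C'}\|v\|^2,
\]
provided that $M$ and then $\tau$ are large. For large $\tau$ the estimate persists when bounded terms of order zero are added. Such terms arise from conjugating by $e^{-\psi}$ and from taking the adjoint of $\p_1+\varrho\p_2$. The lemma follows by duality.
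\end{proof}

\end{document}
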